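\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title[Smooth skew products satisfy the Polynomial Sarnak Conjecture]{Smooth skew products satisfy the\\ Polynomial Sarnak Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Polynomial Sarnak Conjecture is known to fail for minimal zero entropy systems, and even for a continuous skew product on the two-torus. We prove that it holds for every $C^\infty$ skew product $(x,y) \mapsto (x+\alpha, Uy+g(x))$ of $\T \times \T^b$ with $U$ unipotent. No condition is placed on $\alpha$, and for smooth observables the averages are $O((\log N)^{-A})$ for every $A$, uniformly in $\alpha$ and the initial point.

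The regularity assumption is optimal: for every finite $r$, the conjecture fails for a minimal $C^r$ skew product on the two-torus. It also fails for a minimal zero entropy $C^\infty$ diffeomorphism which is not of this form.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Sarnak has conjectured that no \textbf{topological dynamical system} of zero \textbf{entropy} can predict the M\"obius function $\mu$. (Terminology is collected in Section~\ref{defs}.)

\begin{conj}[Sarnak Conjecture]\label{sarnak}
For every zero entropy system $(X,T)$, every $x \in X$ and every $f \in C(X)$, the averages $\frac1N \sum_{n=1}^N \mu(n) f(T^n x)$ tend to $0$.
\end{conj}

Eisner proposed that for \textbf{minimal} systems the orbit may be sampled along any polynomial.

\begin{conj}[Polynomial Sarnak Conjecture (\cite{Eisner}, Conjecture 2.3)]\label{poly}
For every minimal zero entropy system $(X,T)$, every $x \in X$, every $f \in C(X)$ and every polynomial $p : \N \to \N_0$,
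\[
\frac1N \sum_{n=1}^N \mu(n) f(T^{p(n)} x) \to 0.
\]
\end{conj}

This is true for nilsystems, by a theorem of Green and Tao (\cite{GTmob}; see \cite{Eisner}), but it is false in general. For $p(n) = n^2$, Kanigowski, Lema\'nczyk, and Radziwi\l\l\ (\cite{KLR}) disproved it with a continuous skew product on $\T^2$, and Lian and Shi (\cite{LianShi}) did so with a Toeplitz subshift. Pavlov, building on \cite{PavlovThesis}, then showed that its hypotheses impose no restriction at all along sparse sets.

\begin{theorem}[\cite{Pavlov}, Theorem 5]\label{oldthm}
Let $\{s_1 < s_2 < \cdots\} \subset \N$ have zero Banach density and let $\mathcal A$ be finite. Some minimal zero entropy subshift on $\mathcal A$ contains, for each $u \in \mathcal A^{\N}$, a point whose letter at $s_n$ is $u(n)$ for every $n$.
\end{theorem}

The question which remains is what further structure makes Conjecture~\ref{poly} true. The natural test case beyond nilsystems is the class of \textbf{skew products}
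\begin{equation}\label{skew}
T : \T \times \T^b \to \T \times \T^b, \qquad T(x,y) = (x + \alpha,\ Uy + g(x)),
\end{equation}
where $U$ is a unipotent integer matrix and $g : \T \to \T^b$ is continuous. These maps have zero entropy, but even analytic ones can be minimal and have divergent ergodic averages (\cite{Furstenberg}). For $b=1$, Conjecture~\ref{sarnak} was proved for a class of analytic $g$ by Liu and Sarnak (\cite{LiuSarnak}), and then for all $g$ which are analytic (\cite{Wang}), $C^\infty$ (\cite{HWY}), $C^{2+\varepsilon}$ (\cite{KLRrigid}) and $C^{1+\varepsilon}$ (\cite{deFaveri}); see \cite{CWZ} for a recent account. Along sparse sets, orbits of uniquely ergodic analytic skew products on $\T^2$ equidistribute at prime times (\cite{KLR}), and Kasprzak (\cite{Kasprzak}) proved equidistribution along squares under a rigidity hypothesis.

There has been reason to doubt that $C^\infty$ regularity helps along sparse sets. The counterexample of \cite{KLR} has the form \eqref{skew}, those of \cite{PavlovThesis} on tori are built from such maps, and \cite[Remark 4]{Pavlov} suggests that $C^\infty$ skew products may average badly. We show that for Conjecture~\ref{poly}, smoothness is exactly the missing hypothesis.

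\begin{theorem}\label{mainthm}
For all $b, d \in \N$ there is $r(b,d) \in \N$ with the following property. Let $T$ be a skew product \eqref{skew} with $g$ of class $C^{r(b,d)}$, and let $p : \N \to \N_0$ be a polynomial of degree $d$. Then for every continuous $f$,
\[
\frac1N \sum_{n=1}^N \mu(n) f\big(T^{p(n)}(x,y)\big) \to 0
\]
uniformly in $(x,y)$ and $\alpha$. If $f$ is $C^\infty$, then these averages are $O((\log N)^{-A})$ for every $A$, again uniformly in $(x,y)$ and $\alpha$.
\end{theorem}

In particular, \textbf{every $C^\infty$ skew product \eqref{skew} satisfies the Polynomial Sarnak Conjecture}, whether or not it is minimal. We know of no earlier proof of this even for analytic $g$ and $p(n) = n^2$. The rate is the one in Davenport's theorem for rotations, and for arbitrary $\alpha$ it appears to be new even when $p(n)=n$.

Conjecture~\ref{sarnak} needs very little regularity of $g$. In contrast, no finite amount suffices for Conjecture~\ref{poly}.

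\begin{theorem}\label{sharp}
Let $p : \N \to \N_0$ be a polynomial of degree $d \geq 2$. There is a minimal skew product $T$ on $\T^2$, of class $C^s$ for every real $s < d-1$, such that for $f(x,y) = \cos 2\pi y$,
\[
\limsup_{N \to \infty} \frac1N \sum_{n=1}^N \mu(n) f\big(T^{p(n)}(0,0)\big) = \frac{6}{\pi^2}.
\]
\end{theorem}

Nor can the form \eqref{skew} be dropped. The existence of smooth counterexamples is indicated in \cite[Remark 4]{Pavlov}. We give a short independent proof, which handles all nonlinear polynomials at once.

\begin{theorem}\label{smoothex}
There are a minimal, volume-preserving, zero entropy $C^\infty$ diffeomorphism $S$ of a closed $4$-manifold, a point $x$ and a continuous function $f$ such that $\limsup \frac1N \sum_{n=1}^N \mu(n) f(S^{p(n)}x) = 6/\pi^2$ for every polynomial $p : \N \to \N_0$ of degree at least $2$.
\end{theorem}

Theorem~\ref{mainthm} reduces to estimating sums $\sum \mu(n) e(\Phi(p(n)\alpha) + R(n))$, where $R$ is a polynomial and $\Phi$ is a smooth function on $\T$ which may be as large as a power of $N$. The idea of replacing such a phase locally by a polynomial, and then using short interval estimates, is from \cite{KLR}. Here it meets an obstacle. Approximating $\Phi$ in degree $J$ takes about $N^{O(1/J)}$ arcs, and the savings available in degree $J$ are too small to pay for so many.

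We therefore divide $\T$ according to the size of one derivative $\Phi^{(J)}$. Where it is large, we average over progressions along which $p(n)\alpha$ moves by prescribed tiny amounts. This gives cancellation with no loss from the number of arcs. Where it is small, very few arcs are needed, and on each we have a bracket polynomial. An inverse theorem from \cite{MSTT}, which develops the method of \cite{GTmob}, shows that at most one Fourier mode of each arc can correlate with $\mu$. Each arc then contributes in proportion to its length, so logarithmic savings suffice.

\section{Definitions and quoted results}\label{defs}

A \textbf{topological dynamical system} is a homeomorphism $T$ of a compact metric space $X$, and it is \textbf{minimal} if all of its orbits are dense. \textbf{Entropy} means topological entropy. We use only that a diffeomorphism $S$ of a closed $k$-manifold has entropy at most $\frac km \log^+ \|DS^m\|_\infty$ for each $m \in \N$.

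We write $\T = \R/\Z$, $e(t) = e^{2\pi i t}$, $\|t\|$ for the distance from $t$ to $\Z$, $\tau$ for the divisor function, and $\E$ for an average. Implied constants may always depend on the degrees of the polynomials involved. For the following estimates of Weyl and Vinogradov, see \cite[Section 4]{GTorbit}.

\begin{lemma}\label{weyl}
Let $\phi(t) = \sum_{j \leq D} \phi_j t^j$ be a real polynomial and let $\Delta \geq 2$.
\begin{enumerate}
\item[(a)] If $|\sum_{t=1}^Z e(\phi(t))| \geq Z/\Delta$, then there is a positive integer $q \leq \Delta^{O(1)}$ with $\|q\phi_j\| \leq \Delta^{O(1)} Z^{-j}$ for $1 \leq j \leq D$.
\item[(b)] Let $Z$ and $1/\varepsilon$ exceed a sufficiently large power of $\Delta$. If $\|\phi(t)\| \leq \varepsilon$ for at least $Z/\Delta$ integers in an interval of length $Z$, then there is a positive integer $q \leq \Delta^{O(1)}$ with $\|q \phi_D\| \leq \varepsilon \Delta^{O(1)} Z^{-D}$.
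\end{enumerate}
\end{lemma}

Throughout this section and the next, $N$ is a large integer and
\[
I = (N, N+H] \cap \Z, \qquad N^{9/10} \leq H \leq N, \qquad t_n = (n-N)/H.
\]

\begin{theorem}[Matom\"aki and Shao \cite{MS}]\label{MSthm}
For every $A$ and $D$, we have $\sum_{n \in I} \mu(n) e(\phi(n)) \ll_{A,D} H (\log N)^{-A}$ uniformly over real polynomials $\phi$ of degree at most $D$.
\end{theorem}

By Vaughan's identity, for $n \in I$,
\begin{equation}\label{vaughan}
\mu(n) = \sum_{\substack{lm = n \\ l \leq N^{2/3}}} a_l \ + \sum_{\substack{lm = n \\ l, m > N^{1/3}}} \mu(l)\, b_m, \qquad |a_l| \leq \tau(l), \quad |b_m| \leq \tau(m).
\end{equation}
We call these the \textbf{type I} and \textbf{type II} parts of $\mu$.

Given a bound $D$ on degrees, call a sequence $W$ of modulus $1$ on $I$ \textbf{$\Delta$-regular} if there are a positive integer $q \leq \Delta$ and a real $\vartheta$ with $|\vartheta| \leq \Delta (N/H)^{D+1}$ such that $W'(n) = W(n) n^{-i\vartheta}$ satisfies
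\[
\sum_{n,\, n+q \in I} |W'(n+q) - W'(n)| \leq \Delta.
\]
The product or quotient of two $\Delta$-regular sequences is $\Delta^{O(1)}$-regular.

The next statement is \cite[Theorem 4.2(i)--(iii)]{MSTT}, applied to the two parts of \eqref{vaughan}. The other alternative allowed there, namely $H \ll \Delta^{O(1)} N^{2/3}$, is excluded by our assumptions.

\begin{theorem}[Matom\"aki, Shao, Tao, and Ter\"av\"ainen]\label{inverse}
Let $(\log N)^{20} \leq \Delta \leq N^c$, where $c>0$ is small enough in terms of the fixed data below.
\begin{enumerate}
\item[(a)] Fix a filtered nilmanifold $G/\Gamma$, with $G$ connected, simply connected, nonabelian and with one-dimensional center. Let $F : G/\Gamma \to \mathbb C$ have Lipschitz norm at most $\Delta$ and transform under the center by a fixed nontrivial character. Let $\gamma$ be a polynomial sequence in $G$, and suppose that $|\sum_{n \in I'} \mu(n) F(\gamma(n)\Gamma)| \geq H/\Delta$ for some interval $I' \subset I$. Then there is a nonzero continuous homomorphism $\eta : G \to \R$ of norm at most $\Delta^{O(1)}$, with $\eta(\Gamma) \subset \Z$, such that $\phi = \eta \circ \gamma$ satisfies
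\begin{equation}\label{major}
\phi(n) = \sum_i \nu_i \binom{n-N}{i}, \qquad \|\nu_i\| \leq \Delta^{O(1)} H^{-i} \quad (i \geq 1).
\end{equation}
\item[(b)] If $\phi$ is a real polynomial of degree at most $D$ and $|\sum_{n \in I} \mu(n) e(\phi(n))| \geq H/\Delta$, then $e(\phi)$ is $\Delta^{O(1)}$-regular.
\end{enumerate}
\end{theorem}

We need (a) only for bracket polynomials, which are nilsequences in the familiar way (see \cite{BL}).

\begin{corollary}\label{bracket}
Let $\Delta$ be as above. Let $\omega(n)$ and $R(n,z)$ be real polynomials of bounded degree, where $R$ has degree at most $j$ in $z$ and $j \geq 1$. Let $a(n)$ be the coefficient of $z^j$. Let $\psi$ be supported in $[-1,2]$, with $\|\psi\|_{C^1} \leq \Delta$. If
\[
\Big| \sum_{n \in I'} \mu(n) \sum_{z \in \Z} \psi(\omega(n) - z)\, e(R(n,z)) \Big| \geq H/\Delta
\]
for an interval $I' \subset I$, then there are integers $k_1, k_2$, not both zero and of size at most $\Delta^{O(1)}$, such that $\phi = k_1 \omega + k_2 a$ satisfies \eqref{major}.
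\end{corollary}

\begin{proof}
Let $G$ consist of the pairs $(x,P)$, where $x \in \R$ and $P$ is a real polynomial of degree at most $j$, with the law $(x,P)(x',P') = (x+x', P + P'(\cdot - x))$. Let $\Gamma$ be the lattice of pairs with $x \in \Z$ and $P$ having integer coefficients. The center consists of the pairs $(0,P)$ with $P$ constant, and $[G,G]$ consists of those with $\deg P < j$. So the possible homomorphisms $\eta$ are the integer combinations of $x$ and the degree $j$ coefficient of $P$.

The function $F(x,P) = \sum_z \psi(x-z) e(P(x-z))$ is right $\Gamma$-invariant and has Lipschitz norm $O(\Delta)$. Adding a constant $t$ to $P$ multiplies it by $e(t)$. The sequence $\gamma(n) = (\omega(n), R(n, \omega(n) - \cdot))$ is polynomial for the filtration obtained by repeating each term of the lower central series a bounded number of times. Now apply Theorem~\ref{inverse}(a).
\end{proof}

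\section{Proof of Theorem~\ref{mainthm}}\label{proof}

The theorem rests on the following estimate.

\begin{proposition}\label{key}
For all $d, C \in \N$ there are $r \in \N$ and $c>0$ with the following property. Let $(\log N)^{1/c} \leq Q \leq N$. Let $\omega$ be a real polynomial of degree $d$ whose leading coefficient $\beta$ satisfies
\begin{equation}\label{dio}
\|k\beta\| > Q\,(N/H^2)^d \qquad (1 \leq k \leq Q).
\end{equation}
Let $R$ be a real polynomial of degree at most $C$, and let $\Phi : \T \to \R$ satisfy $\|\Phi\|_{C^r} \leq Q^C$. Then for every $A$,
\[
\sum_{n \in I} \mu(n)\, e\big(\Phi(\omega(n)) + R(n)\big) \ll_A H\big(Q^{-c} + (\log N)^{-A}\big).
\]
\end{proposition}

When using \eqref{dio}, note that $H^{-d} \leq N H^{-d-1} \leq (N/H^2)^d$.

\begin{proof}[Proof of Theorem~\ref{mainthm}, assuming Proposition~\ref{key}]
Put $E = db(b+2)$, $s = 20(E+2)$ and $C = 200(E+1) + ds$. Take $r$ and $c$ from Proposition~\ref{key}, increasing $r$ so that $r \geq s$, and let $r(b,d) = r+2$. Constants in this proof may depend on $p$, $U$ and $g$, but not on $\alpha$, $x$ or $y$. We will show that
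\begin{equation}\label{goal}
\sum_{N < n \leq 2N} \mu(n) f\big(T^{p(n)}(x,y)\big) \ll_A N (\log N)^{-A}
\end{equation}
uniformly for characters $f(x,y) = e(k_0 x + \xi \cdot y)$ with $|\xi| \leq \log N$. Summing over dyadic ranges and over the Fourier series then proves the statement for $C^\infty$ functions, and uniform approximation gives the one for continuous functions.

Lift $g$ to $g(x) = xv + \sum_k \hat g(k) e(kx)$, with $v \in \Z^b$ and $|\hat g(k)| \ll (1+|k|)^{-r-2}$. The second coordinate of $T^m(x,y)$ is
\[
U^m y + \sum_{j=0}^{m-1} U^{m-1-j} g(x + j\alpha).
\]
Since $U^m$ is a polynomial in $m$ of degree less than $b$, the terms coming from $y$ and $v$ are polynomials in $m$ of degree at most $b+1$. Let $M = \max_{n \leq 2N} p(n) \asymp N^d$ and $0 \leq m \leq M$. For the frequencies with $\|k\alpha\| < M^{-b-2}$, replacing $e(kj\alpha)$ by $1$ costs $O(1/M)$ in total and leaves another such polynomial. For the other frequencies, use
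\[
\sum_{j=0}^{m-1} U^{m-1-j} e(kj\alpha) = (e(k\alpha) - U)^{-1} (e(km\alpha) - U^m),
\]
where the inverse matrix has norm $O(\|k\alpha\|^{-b})$. We obtain
\[
f(T^m(x,y)) = e\big(\Phi(x + m\alpha) + R(m)\big) + O(|\xi|/M),
\]
where $R$ is a real polynomial of degree at most $b+1$ and
\[
\Phi(t) = \sum_{\|k\alpha\| \geq M^{-b-2}} \xi \cdot (e(k\alpha) - U)^{-1} \hat g(k)\, e(kt).
\]
This function is real, and $\|\Phi\|_{C^r} \leq N^{E+1}$. Put $\omega(n) = x + p(n)\alpha$. Its leading coefficient $\beta$ satisfies $d!\,\beta = u\alpha$ for a positive integer $u$ depending only on $p$, and so $\|ku\alpha\| \leq d!\, \|k\beta\|$.

Suppose first that $\|k\alpha\| > N^{1/100-d}$ for all $1 \leq k \leq N^{1/100}$. Then \eqref{dio} holds with $H = N$ and $Q = N^{1/200}$, and Proposition~\ref{key} gives \eqref{goal}.

Otherwise $\alpha = a/q + \theta$ with $(a,q)=1$, $q \leq N^{1/100}$ and $|\theta| \leq N^{1/100-d}$. The frequencies $|k| > N^{1/2}$ contribute $O(1/N)$ to $\Phi$. Split the rest as $\Phi_1 + \Phi_2$, where $\Phi_1$ contains the multiples of $q$. If $q \nmid k$ and $|k| \leq N^{1/2}$, then $\|k\alpha\| \geq 1/(2q)$. Therefore
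\[
\|\Phi_1\|_{C^r} \leq N^{E+1}, \qquad \|\Phi_2\|_{C^r} \ll q^b \log N.
\]
Apart from a negligible remainder, divide $(N,2N]$ into intervals of length $H = \lceil (2N)^{9/10} \rceil$. On each of them $p(n)\theta$ varies by $O(N^{-9/100})$. By Taylor's theorem of order $s$, the sequence $\Phi_1(\omega(n)) = \Phi_1(x + p(n)\theta)$ is there within $O(1/N)$ of a polynomial of degree at most $ds$. It remains to bound $\sum \mu(n) e(\Phi_2(\omega(n)) + R'(n))$ over such an interval, where $\deg R' \leq ds$.

Let $B = 2(A+2)/c$. If $q \leq (\log N)^B$, then on this interval $\Phi_2(\omega(n))$ is within $O(N^{-1/20})$ of a sequence of period $d!\,q$. We expand the exponential of that sequence into $d!\,q$ linear phases and apply Theorem~\ref{MSthm} with exponent $A+B$. If $q > (\log N)^B$, take $Q = q^{1/2}$. For $1 \leq k \leq Q$ we have $\|k\beta\| \geq 1/(2\, d!\, q)$, so \eqref{dio} holds. Also $\|\Phi_2\|_{C^r} \leq Q^C$, so Proposition~\ref{key} applies. Either way the interval contributes $O(H(\log N)^{-A})$, which proves \eqref{goal}.
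\end{proof}

For the proof of Proposition~\ref{key} we need two lemmas.

\begin{lemma}\label{regular}
Let $\phi(n) = \lambda n^d + \cdots$ be a real polynomial of degree at most $d$, where $1 \leq d \leq D$. If $e(\phi)$ is $\Delta$-regular with $\log N \leq \Delta \leq N^{1/100}$, then $\|k\lambda\| \leq \Delta^{O(1)} N H^{-d-1}$ for some positive integer $k \leq \Delta^{O(1)}$.
\end{lemma}

\begin{proof}
Let $q$ and $\vartheta$ be as in the definition, and put $Z = \lfloor H/(2q\Delta^2) \rfloor \geq N^{4/5}$. By the pigeonhole principle there is a progression $n_0 + qt$, $0 \leq t \leq Z$, in $I$ on which $\phi(n) - \frac{\vartheta}{2\pi} \log n$ is within $O(1/\Delta)$ of a constant modulo $1$. By the bound on $\vartheta$, on this progression
\[
\frac{\vartheta}{2\pi} \log(n_0 + qt) = \sum_{j=0}^{D+1} c_j t^j + O(1/\Delta), \qquad |c_j| = \frac{|\vartheta|}{2\pi j} \Big(\frac q{n_0}\Big)^j \quad (j \geq 1).
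\]
So the polynomial $\phi(n_0+qt) - \sum_j c_j t^j$ is the sum of a constant, an integer sequence and an error $O(1/\Delta)$. The $(D+2)$-nd differences of the integer sequence are $O(1/\Delta)$, hence zero. Thus the integer sequence and the error are both polynomials. It follows that for $j \geq 1$, the coefficient of $t^j$ in $\phi(n_0+qt) - \sum_i c_i t^i$ is within $O(Z^{-j})$ of a multiple of $1/(D+1)!$.

We have $|c_{D+1}| \ll Z^{-D-1}$ directly. If $j \geq d$ and $|c_{j+1}| \ll Z^{-j-1}$, then $|c_j| \ll N Z^{-j-1} = o(1)$. When $j > d$, the coefficient of $t^j$ is $-c_j$, so this improves to $|c_j| \ll Z^{-j}$. By descending induction $|c_d| \ll N Z^{-d-1}$. The coefficient of $t^d$ is $\lambda q^d - c_d$, so we may take $k = (D+1)!\, q^d$.
\end{proof}

The important feature of the next lemma is the factor $\|\psi\|_{L^1}$.

\begin{lemma}\label{flat}
For all $d, D_0 \in \N$ there is $\kappa > 0$ with the following property. Let $\omega$ have degree $d$ and satisfy \eqref{dio}, where $Q \leq N$, and let $(\log N)^{20} \leq \Delta \leq Q^\kappa$. Let $\psi$ be supported in $[-1,2]$ with $\|\psi\|_{C^2} \leq \Delta$, and let $R(n,z)$ be a real polynomial of degree at most $D_0$. Then
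\[
\sum_{n \in I} \mu(n) \sum_{z \in \Z} \psi(\omega(n) - z)\, e(R(n,z)) \ll_A \frac H\Delta + \|\psi\|_{L^1} \frac{H}{(\log N)^{A}}.
\]
\end{lemma}

\begin{proof}
Call the sum $\Sigma$; we may assume that $|\Sigma| \geq H/\Delta$. All degrees and all exponents $O(1)$ below depend only on $d$ and $D_0$. We take $\kappa$ so small that each quantity $\Delta^{O(1)}$ is less than $Q$, and small enough for Theorem~\ref{inverse} and Lemma~\ref{regular} to apply.

We claim that for $j = D_0, D_0 - 1, \ldots, 0$ there is an identity of polynomials
\begin{equation}\label{decomp}
R(n,z) = R_j(n,z) + \rho(n,z) + \sigma(t_n, \omega(n) - z),
\end{equation}
where $R_j$ has degree at most $j$ in $z$, the coefficients of $\rho$ lie in $\frac1q\Z$ for some $q \leq \Delta^{O(1)}$, and the coefficients of $\sigma$ have size at most $\Delta^{O(1)}$. For $j = D_0$, take $\rho = \sigma = 0$.

Suppose that \eqref{decomp} holds for some $j \geq 1$. Divide $I$ into $\Delta^{O(1)}$ intervals, on each of which $\sigma(t_n,u)$ varies by at most $\Delta^{-3}$ for every $u \in [-1,2]$. Replacing $t_n$ by a constant on each interval changes $\Sigma$ by $O(H\Delta^{-2})$, and lets us absorb $e(\sigma)$ into $\psi$. Next expand $e(\rho(n,z))$ into the $q^2$ characters $e((ln + l'z)/q)$. One interval and one character give a sum of size at least $H \Delta^{-O(1)}$, and to this sum we apply Corollary~\ref{bracket}.

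If $k_2 = 0$, then \eqref{major} gives $\|d!\,k_1\beta\| \leq \Delta^{O(1)} H^{-d}$, contradicting \eqref{dio}. So $k_2 \neq 0$. Split each $\nu_i$, including $\nu_0$, into its nearest integer and a remainder, and divide by $k_2$. This shows that the coefficient of $z^j$ in $R_j$ has the form
\[
\lambda\, \omega(n) + \rho_1(n) + \sigma_1(t_n),
\]
where $\lambda$ is a rational of height at most $\Delta^{O(1)}$, and $\rho_1, \sigma_1$ obey bounds of the same kind as $\rho, \sigma$. Therefore
\[
R_j - \Big( \rho_1(n) z^j + \frac{\lambda z^{j+1}}{j+1} \Big) - \Big( \sigma_1(t_n) (z - \omega(n))^j - \frac{\lambda (z - \omega(n))^{j+1}}{j+1} \Big)
\]
has degree at most $j-1$ in $z$. We add the first bracket to $\rho$ and the second to $\sigma$, and \textbf{the claim follows}.

Now use \eqref{decomp} with $j=0$. The inner sum in $\Sigma$ equals $e(R_0(n)) \Psi_n(\omega(n)/q)$, where
\[
\Psi_n(y) = \sum_{z \in \Z} \psi(qy - z)\, e\big(\rho(n,z) + \sigma(t_n, qy - z)\big).
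\]
This function has period $1$ and $C^2$ norm at most $\Delta^{O(1)}$. Truncating its Fourier series at a suitable $K = \Delta^{O(1)}$ gives
\[
\Sigma = \sum_{|k| \leq K} \frac1q \sum_{z=0}^{q-1} \int_{\R} \psi(u)\, e\Big({-\frac{k(u+z)}q}\Big)\, \Sigma(k,z,u)\, du + O(H/\Delta),
\]
where
\[
\Sigma(k,z,u) = \sum_{n \in I} \mu(n)\, e\big(R_0(n) + \rho(n,z) + \sigma(t_n,u) + k\omega(n)/q\big).
\]
Call $k$ exceptional if $|\Sigma(k,z,u)| \geq H/(K\Delta^2)$ for some $z$ and some $u \in [-1,2]$. The other $k$ contribute $O(H/\Delta)$ in total.

For fixed $z$ and $u$, the sequences $e(\rho(n,z))$ and $e(\sigma(t_n,u))$ are $\Delta^{O(1)}$-regular, with $\vartheta = 0$. So by Theorem~\ref{inverse}(b), $e(R_0 + k\omega/q)$ is $\Delta^{O(1)}$-regular for each exceptional $k$. If $k \neq k'$ were both exceptional, then $e((k-k')\omega/q)$ would be $\Delta^{O(1)}$-regular. Lemma~\ref{regular}, after multiplication by $q$, would then contradict \eqref{dio}. Hence \textbf{at most one $k$ is exceptional}. By Theorem~\ref{MSthm}, it contributes $O(\|\psi\|_{L^1} H (\log N)^{-A})$.
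\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
The order in which parameters are chosen matters. Let $c_1 > 0$ be small in terms of $d$, let $c_2 > 0$ be small in terms of $d$ and $c_1$, and put
\[
Q_1 = Q^{c_1}, \qquad \delta = Q^{-c_2}, \qquad J = \lceil (C+2)/c_2 \rceil.
\]
Take $\kappa$ from Lemma~\ref{flat} with $D_0 = Jd$. Then set $\varepsilon = \min(c_2/10, \kappa/(20J))$ and
\[
K_0 = \lfloor Q^{\varepsilon} \rfloor, \qquad K_1 = \lfloor Q^{\kappa/3} \rfloor, \qquad r = J + \lceil (C+1)/\varepsilon \rceil.
\]
Thus
\begin{equation}\label{params}
Q^C \delta^J \leq Q^{-2}, \qquad K_0^{2J+2} \leq K_1, \qquad Q^C K_0^{J-r} \ll Q^{-1}.
\end{equation}
Finally $c$ is taken small in terms of all these exponents. In particular, each fixed power of $\log N$ below is absorbed by the power savings in $Q$.

Fix a smooth $\chi : \R \to [0,1]$ supported in $[-1,1]$ with $\sum_{i \in \Z} \chi(t-i) = 1$. For $0 \leq i < K_0$, call $V_i = [(i-1)/K_0, (i+1)/K_0]$ \textbf{flat} if $|\Phi^{(J)}| \leq K_1$ on $V_i$, and \textbf{curved} otherwise. Let $\chi_* : \T \to [0,1]$ be the periodization of the sum of $\chi(K_0 y - i)$ over the curved $V_i$, and put $w = \chi_* e(\Phi)$. We treat $e(\Phi) - w$ and $w$ separately.

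\medskip
\noindent\textbf{The flat part.} The function $1 - \chi_*$ is the periodization of a sum of $O(K_1)$ functions $\psi(y) = \chi(K_0 y - i) \chi(K_1 y - i')$ with $V_i$ flat. Their integrals add up to at most $1$. On the support of each, $\Phi$ is within $O(K_1^{1-J})$ of a polynomial $\Theta$ of degree less than $J$. Apply Lemma~\ref{flat} with $\Delta = K_1^3$ and the polynomial $R(n) + \Theta(\omega(n) - z)$, and sum over the $\psi$. The flat part contributes $O(H/K_1 + H(\log N)^{-A})$.

\medskip
\noindent\textbf{Derivatives on the curved part.} Let $V_i$ be curved, and let $P$ be the Taylor polynomial of $\Phi^{(J)}$ of degree $r-J-1$ at its midpoint. By \eqref{params}, on $V_i$ we have $\Phi^{(j)} = P^{(j-J)} + O(K_0^{j-J})$ for $J \leq j < r$. In particular $B = \max_{V_i} |P| \geq K_1/2$. Markov's inequality for polynomials gives $|P^{(j-J)}| \ll B K_0^{j-J}$ on $V_i$. By the Remez inequality, $\{y \in V_i : |P(y)| \leq B/K_0\}$ consists of $O(1)$ intervals of total length $O(K_0^{-1-1/r})$.

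Hence there is a set $\mathcal B \subset \T$, a union of $O(K_0)$ arcs of total length $O(K_0^{-1/r})$, such that whenever $\chi_*(y) \neq 0$ and $y \notin \mathcal B$,
\begin{equation}\label{good}
|\Phi^{(J)}(y)| \gg K_1/K_0, \qquad |\Phi^{(j)}(y)| \ll K_0^{j-J+1} |\Phi^{(J)}(y)| \quad (J < j < r).
\end{equation}

\medskip
\noindent\textbf{Cancellation on the curved part.} Let $\mathcal J$ be an interval of $M \geq N^{1/5}$ integers. Let $\vec\omega = (\omega_1, \omega_2)$ be a pair of real polynomials of degree $d$, whose vector $\vec\beta$ of leading coefficients satisfies
\begin{equation}\label{joint}
\|k \cdot \vec\beta\| > Q_1 M^{-d} \quad \text{for all integer vectors } k \text{ with } 0 < |k| \leq Q_1.
\end{equation}
Let $W(m) = w(\omega_1(m)) \overline{w(\omega_2(m))}\, e(R'(m))$, where $R'$ is a real polynomial of degree at most $C$. We claim that
\begin{equation}\label{cancel}
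\E_{m \in \mathcal J} W(m) \ll Q^{-c_3}
\end{equation}
for some $c_3 = c_3(d,C) > 0$. The same holds, with the same proof, if $\omega_2$ is omitted from both the hypothesis and the definition of $W$.

Write
\[
\vec\omega(m + th) = \vec\omega(m) + \sum_{i=1}^d u_i(m,h)\, t^i, \qquad u_i(m,h) = h^i\, \vec\omega^{(i)}(m)/i!,
\]
and regard $u = (u_1, \ldots, u_d)$ as a point of $\T^{2d}$. Let $\Xi \geq 0$ be a product of rescaled smooth bumps on $\T^{2d}$, with integral $1$. We take it to be supported where the first coordinate of $u_d$ lies in $[\delta/2, \delta]$ and all other coordinates of $u$ lie in $[-\delta^2, \delta^2]$. Thus $\Xi \ll \delta^{-4d}$. Put $Z = \lfloor (\delta K_0^2)^{-1/d} \rfloor \leq 1/\delta$ and $M' = \lfloor M \delta^{4d+2} \rfloor$. We first show that
\begin{equation}\label{weight}
\E_{m \in \mathcal J} \big| \E_{1 \leq h \leq M'}\, \Xi(u(m - th, h)) - 1 \big| \ll \delta \qquad (0 \leq t \leq Z).
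\end{equation}
In the proof of \eqref{weight}, all exponents $O(1)$ depend only on $d$.

Truncating the Fourier series of $\Xi$ at frequency $\delta^{-3}$ costs $O(\delta)$. Also, $u(m-th,h)$ is obtained from $u(m,h)$ by a unipotent integer matrix with entries $O(Z^d)$. So if \eqref{weight} fails, there is a nonzero $k = (k_1, \ldots, k_d)$ with $|k| \leq \delta^{-O(1)}$ such that $|\E_h\, e(k \cdot u(m,h))| \geq \delta^{O(1)}$ for at least $\delta^{O(1)} M$ values of $m$. Choose $i$ with $k_i \neq 0$. By Lemma~\ref{weyl}(a) and the pigeonhole principle, there is a single $q \leq \delta^{-O(1)}$ such that
\[
\big\| q\, k_i \cdot \vec\omega^{(i)}(m)/i! \big\| \leq \delta^{-O(1)} M^{-i}
\]
for at least $\delta^{O(1)} M$ values of $m$. The coefficient of $m^{d-i}$ in this polynomial is $q \binom di k_i \cdot \vec\beta$. Lemma~\ref{weyl}(b), which is not needed if $i=d$, gives $\|q' k_i \cdot \vec\beta\| \leq \delta^{-O(1)} M^{-d}$ with $1 \leq q' \leq \delta^{-O(1)}$. This contradicts \eqref{joint} if $c_2$ is small enough, and \eqref{weight} is proved.

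Insert the weight from \eqref{weight}, replace $m$ by $m+th$, and average over $t$. The ends of $\mathcal J$ cause an error $O(\delta^{-4d} Z M'/M) = O(\delta)$. We get
\begin{equation}\label{averaged}
\E_{m \in \mathcal J} W(m) = \E_{m \in \mathcal J}\, \E_{1 \leq h \leq M'}\, \Xi(u(m,h))\, \E_{1 \leq t \leq Z} W(m + th) + O(\delta).
\end{equation}
By \eqref{joint}, Lemma~\ref{weyl}(a) and the Erd\H os--Tur\'an inequality, the sequence $(\omega_1(m))_{m \in \mathcal J}$ has discrepancy $O(\delta)$ modulo $1$. Together with the case $t=0$ of \eqref{weight}, this shows that the $m$ with $\omega_1(m) \in \mathcal B$ contribute $O(K_0^{-1/r} + K_0\delta)$ to \eqref{averaged}.

Now fix $(m,h)$ with $\Xi(u(m,h)) \neq 0$ and $y = \omega_1(m) \notin \mathcal B$, and replace the $u_i$ by their small real representatives. For $1 \leq t \leq Z$, both coordinates of $\sum_i u_i t^i$ are $O(K_0^{-2})$. So the two factors $\chi_*$ in $W(m+th)$ are within $O(1/K_0)$ of their values at $t=0$. If $\chi_*(y) = 0$, the average over $t$ is therefore $O(1/K_0)$.

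Otherwise \eqref{good} holds. Expand both occurrences of $\Phi$ by Taylor's theorem of order $r$. Up to an error $O(1/Q)$, the phase of $W(m+th)$ becomes a polynomial in $t$ of degree at most $rd$. Let $\lambda$ be its coefficient of $t^{Jd}$. There are three sources to consider.
\begin{itemize}
\item The polynomial $R'$ contributes nothing, since $C < Jd$.
\item The term $\Phi(\omega_2)$ contributes $O(Q^C \delta^{2J}) = O(Q^{-2}\delta^J)$.
\item If $u' \in [\delta/2,\delta]$ is the first coordinate of $u_d$, then by \eqref{good} the term $\Phi(\omega_1)$ contributes
\[
\frac{\Phi^{(J)}(y)}{J!} (u')^J + O\Big( \sum_{J < j < r} |\Phi^{(j)}(y)|\, \delta^j \Big) = \frac{\Phi^{(J)}(y)}{J!} (u')^J \big(1 + O(K_0^2 \delta)\big).
\]
\end{itemize}
Thus $|\lambda| \asymp |\Phi^{(J)}(y)|\, \delta^J$. By \eqref{params} and \eqref{good},
\[
|\lambda| \ll Q^{-2}, \qquad |\lambda| Z^{Jd} \gg K_1 K_0^{-2J-1} \geq K_0.
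\]
So $\|q\lambda\| = q|\lambda| \gg K_0 Z^{-Jd}$ for all $1 \leq q \leq K_0$. By Lemma~\ref{weyl}(a), the average over $t$ is bounded by a fixed negative power of $K_0$. The weights in \eqref{averaged} have mean $1 + O(\delta)$, so \eqref{cancel} follows.

\medskip
\noindent\textbf{The type I and type II sums.} It remains to bound $\sum_{n \in I} \mu(n) Y(n)$, where $Y(n) = w(\omega(n)) e(R(n))$. Use \eqref{vaughan} and restrict $l$ to one of $O(\log N)$ dyadic ranges $[L, 2L)$. The exponents $O(1)$ below again depend only on $d$.

In the type I part, the inner sum $\sum_{m : lm \in I} Y(lm)$ has $M \asymp H/L \gg N^{7/30}$ terms, and $\omega(lm)$ has leading coefficient $l^d\beta$. Suppose that \eqref{joint} fails for at least $L/Q_1$ values of $l$. Then for one $k$ with $1 \leq k \leq Q_1$, we have $\|k l^d \beta\| \ll Q_1 (L/H)^d$ for at least $L/Q_1^2$ values of $l$. It follows that $\|q\beta\| \leq Q_1^{O(1)} H^{-d}$ for some $1 \leq q \leq Q_1^{O(1)}$. Indeed, if $L$ exceeds a large power of $Q_1$ this is Lemma~\ref{weyl}(b), and otherwise we take $q = kl^d$ for one such $l$. For small $c_1$ this contradicts \eqref{dio}. So \eqref{cancel} applies to all but $L/Q_1$ values of $l$. By the Cauchy--Schwarz inequality, the range contributes $O(H (\log N)^2 (Q^{-c_3} + Q_1^{-1/2}))$.

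In the type II part, $N^{1/3} \ll L \ll N^{2/3}$. By the Cauchy--Schwarz inequality in $m$, the square of the contribution is
\[
\ll \frac NL (\log N)^3 \sum_{L \leq l, l' < 2L} \Big| \sum_{m :\ lm,\, l'm \in I} Y(lm) \overline{Y(l'm)} \Big|.
\]
The inner sum is over an interval of $O(H/L)$ integers, and it is empty unless $|l - l'| \leq 2LH/N$. So $O(L^2H/N)$ pairs occur. When the interval has fewer than $H/(LQ_1)$ elements, we bound the sum trivially.

Suppose that \eqref{joint} fails for at least $L^2H/(NQ_1)$ of the remaining pairs. By the pigeonhole principle and symmetry, we may fix $l$ and integers $k_1, k_2$ of size at most $Q_1$, with $k_2 \neq 0$, so that
\[
\big\| \big(k_1 l^d + k_2 (l')^d\big) \beta \big\| \leq Q_1^{d+1} (L/H)^d
\]
for $\gg Q_1^{-3} LH/N$ values of $l'$ in an interval of length $4LH/N \gg N^{7/30}$. Lemma~\ref{weyl}(b) then gives $\|q\beta\| \leq Q_1^{O(1)} (N/H^2)^d$ with $1 \leq q \leq Q_1^{O(1)}$, again contradicting \eqref{dio}. So we may apply \eqref{cancel} to all but $L^2H/(NQ_1)$ of these pairs. The square of the contribution is therefore $O(H^2 (\log N)^3 (Q^{-c_3} + Q_1^{-1}))$.

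Summing over $L$, \textbf{the curved part contributes $O(HQ^{-c})$}. This completes the proof of Proposition~\ref{key}, and so of Theorem~\ref{mainthm}.
\end{proof}

\section{Proofs of Theorems~\ref{sharp} and~\ref{smoothex}}\label{examples}

Both constructions use the approximation by conjugation method of Anosov and Katok (\cite{AK}). In the first, values are prescribed by bump functions, as in \cite{PavlovThesis}. The second uses the Baire category form of the method due to Fathi and Herman (\cite{FH}), on the manifold used by Herman in \cite{Herman}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $(k_j)$ be a sequence in $\N$ which takes every value infinitely often. We construct rationals $\alpha_j$ with denominators $q_j$ and smooth functions $\psi_j : \T \to \R$, starting from $\alpha_1 = 0$ and $\psi_1 = 0$. Put $g_j = \psi_j(\cdot + \alpha_j) - \psi_j$ and $T_j(x,y) = (x + \alpha_j, y + g_j(x))$. The second coordinate of $T_j^m(0,0)$ is $\psi_j(m\alpha_j) - \psi_j(0)$.

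Given $\alpha_j$ and $\psi_j$, take $N = N_j$ large, put $M = p(N)$, and define
\[
\alpha_{j+1} = \alpha_j + \frac1{2q_jM}, \qquad \psi_{j+1}(x) = \psi_j(x) + h(q_j x),
\]
with $h$ chosen as follows. For $N/j \leq n \leq N$, the points $q_j p(n) \alpha_{j+1} = p(n)/(2M)$ of $\T$ are at distance $\gg_j 1/N$ from each other and from $0$. Let $h$ be a sum of disjoint bumps at these points, with heights in $[0,1)$, such that $h(0) = 0$ and $\|h\|_{C^i} \ll_{i,j} N^i$. Choose the heights so that
\[
e\big(k_j(\psi_{j+1}(p(n)\alpha_{j+1}) - \psi_{j+1}(0))\big) = \mu(n)
\]
for all squarefree $n$ in this range. With $f_k(x,y) = \cos 2\pi k y$, it follows for large $N$ that
\begin{equation}\label{bias}
\frac1{N_j} \sum_{n=1}^{N_j} \mu(n) f_{k_j}\big(T_{j+1}^{p(n)}(0,0)\big) > \frac6{\pi^2} - \frac3j.
\end{equation}
On the other hand,
\[
g_{j+1}(x) - g_j(x) = \psi_j(x + \alpha_{j+1}) - \psi_j(x + \alpha_j) + h\Big(q_jx + \frac1{2M}\Big) - h(q_jx)
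\]
has $C^i$ norm $O_{i,j}(N^{i+1-d})$. Interpolating between $i = d-2$ and $i = d-1$, its $C^{d-1-1/j}$ norm is $O_j(N^{-1/j})$.

Now \eqref{bias} is stable under uniformly small changes of the map. So if the $N_j$ grow fast enough, then $\alpha_j \to \alpha$ with $0 < \alpha - \alpha_j < 1/(jq_j)$, the $g_j$ converge to some $g$ in $C^s$ for every $s < d-1$, and the limit $T$ satisfies every inequality \eqref{bias}. In particular $\alpha$ is irrational. For each $k$, the M\"obius averages of $f_k$ along $p$ have upper limit $6/\pi^2$, the largest value possible.

If $T$ were not minimal, then by \cite{Furstenberg} there would be $k \in \N$ and a continuous $F$ of modulus $1$ with $e(kg(x)) = F(x+\alpha)/F(x)$. Then $f_k(T^m(0,0))$ would be a continuous function of $m\alpha$, and its M\"obius averages along $p$ would tend to $0$ by Theorem~\ref{MSthm}. Hence \textbf{$T$ is minimal}.
\end{proof}

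\begin{proof}[Proof of Theorem~\ref{smoothex}]
Let $G = \mathrm{PSL}_2(\R)$, let $Y = G/\Lambda$ be the unit tangent bundle of a closed hyperbolic surface, and let $(a_t) \subset G$ give the geodesic flow. A pair $(\alpha, A) \in \R \times C^\infty(\T, G)$ defines a volume-preserving diffeomorphism $S(x,y) = (x+\alpha, A(x)y)$ of $\T \times Y$. For $B \in C^\infty(\T,G)$, write $S_{\alpha,B}$ for the map with $A(x) = B(x+\alpha)B(x)^{-1}$. Then
\[
S_{\alpha,B}^m(x,y) = \big(x + m\alpha,\ B(x+m\alpha)B(x)^{-1}y\big).
\]
The closure $\mathcal Z$ of the set of these pairs is a Baire space, in which the maps $S_{l/q,B}$ with $l/q$ rational are dense. We show that a generic element of $\mathcal Z$ has the required properties.

The iterates of $S_{\alpha,B}$ have uniformly bounded derivatives. So for each $\varepsilon > 0$, the condition that $\|DS^m\|_\infty < e^{\varepsilon m}$ for some $m$ is open and dense. Hence \textbf{a generic $S$ has zero entropy}.

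Let $O \subset \T \times Y$ be nonempty and open. By compactness, it is an open condition that every forward orbit meets $O$. Given $S_{l/q,B}$, choose an open arc $V$ shorter than $1/q$ and a nonempty open $O' \subset Y$ with $(x, B(x)y) \in O$ for all $(x,y) \in V \times O'$. Choose $g_1, \ldots, g_k \in G$ with $\bigcup g_i^{-1} O' = Y$, and a smooth $1/q$-periodic $B' : \T \to G$ taking all the values $g_i$ on $V$. For irrational $\alpha$, each forward orbit of $S_{\alpha, BB'}$ is dense in a curve $\{(x, B(x)B'(x)y) : x \in \T\}$, and every such curve meets $O$. Since $S_{\alpha,BB'} \to S_{l/q,B}$ as $\alpha \to l/q$, the condition is dense. Hence \textbf{a generic $S$ is minimal}.

Fix a continuous $f : Y \to [-1,1]$ equal to $\pm1$ on nonempty open sets $O_\pm$, and regard it as a function on $\T \times Y$. Given $p$ of degree at least $2$, a nonempty open $O \subset Y$ and $j \in \N$, consider the open condition that
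\begin{equation}\label{open}
\frac1N \sum_{n=1}^N \mu(n) f\big(S^{p(n)}(0,y)\big) > \frac6{\pi^2} - \frac1j \quad \text{for some } y \in O \text{ and } N \geq j.
\end{equation}
To see that it is dense, start from $S_{l/q,B}$. Let $\phi : \T \to \R$ be smooth with $\phi(t) = t$ on $[0,1/2]$. For small $\varepsilon > 0$ and large $N$, put
\[
M = p(N), \qquad \alpha = \frac lq + \frac1{2qM}, \qquad B'(x) = a_{2\varepsilon M \phi(qx)}.
\]
The function $2\varepsilon M(\phi(qx + q\alpha) - \phi(qx))$ has $C^i$ norm $O_{i,q}(\varepsilon)$, uniformly in $N$. So $S = S_{\alpha,BB'}$ is as close as we like to $S_{l/q,B}$. For $0 \leq m \leq M$,
\[
S^m(0,y) = \big(m\alpha,\ B(m\alpha)\, a_{\varepsilon m}\, B(0)^{-1} y\big).
\]

There is $\rho > 0$ such that $B(0)^{-1}O$ and all the sets $B(x)^{-1}O_\pm$ contain balls of radius $\rho$. The unstable horocycle flow is minimal (\cite{Hedlund}). So there are $\ell_0, \ell_1 > 0$ such that every unstable horocycle arc of length at least $\ell_1$ has a subarc of length $\ell_0$ in any given ball of radius $\rho$. The map $a_t$ stretches such arcs by $e^t$, and $p(n+1) - p(n) \to \infty$. Choosing nested closed arcs, we find $y \in O$ with $f(S^{p(n)}(0,y)) = \mu(n)$ for all squarefree $n \in [n_0, N]$, where $n_0$ does not depend on $N$. For large $N$ this gives \eqref{open}.

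Thus a generic $S$ satisfies \eqref{open} for all $p$, all $j$, and all $O$ in a countable base. For such an $S$ and for each $p$ and $j$, the inequality in \eqref{open} holds for some $N \geq j$ on a dense open set of $y \in Y$. Any $y$ in the intersection of these countably many sets gives the required point $(0,y)$.
\end{proof}

\begin{remark}
Theorem~\ref{sharp} shows that $r(b,d) \geq d-1$. The value produced by our proof is much larger, and we do not know the optimal regularity for a fixed degree. We also leave open the case of skew products over rotations of higher-dimensional tori. The circle is used in the splitting $\Phi = \Phi_1 + \Phi_2$, where the single denominator $q$ controls both the size of $\Phi_2$ and the equidistribution of $p(n)\alpha$.
\end{remark}

\end{document}
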